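\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbf N}
\newcommand{\ep}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\op}{\operatorname}
\newcommand{\mcl}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{The dense phase of the self-avoiding walk on random quadrangulations:\\ from SLE$_{8/3}$ on $\sqrt{8/3}$-LQG to SLE$_8$ on $\sqrt2$-LQG}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
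\maketitle

\begin{abstract}
Gwynne and Miller showed that a self-avoiding walk on a random quadrangulation, with length comparable to the square root of the area, converges to SLE$_{8/3}$ on $\sqrt{8/3}$-Liouville quantum gravity (LQG). We prove that when the ratio of these two quantities is then sent to infinity, both the curve and the surface change universality class. After uniformization, the walk converges to space-filling SLE$_8$ and the area measure converges to an independent $\sqrt2$-LQG measure. Distances scale, up to polylogarithmic factors, with the exponent given by the dimension of $\sqrt2$-LQG. This establishes the dense polymer phase predicted by Duplantier and Kostov in the near-critical window. Equivalently, an SLE$_{8/3}$ loop on the Brownian sphere which is conditioned to be long becomes SLE$_8$ on the $\sqrt2$-LQG sphere. The proof combines an exact coupling with the mating of trees and a multi-scale bound for conformal moduli which needs no moment estimates.
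\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

\subsubsection{Dilute and dense polymers}

A planar self-avoiding walk (SAW) with weight $x^{\text{length}}$ is expected to have two non-trivial phases. At the critical value of $x$ it is \emph{dilute}, and Lawler, Schramm and Werner \cite{LSW} conjectured that it converges to SLE$_{8/3}$. For larger $x$ it is \emph{dense}. It is then known to fill space \cite{DKY}, and Smirnov \cite{Smi} conjectured that it converges to SLE$_8$.

Duplantier and Kostov \cite{DK} studied both phases on random planar maps, where the walk also acts on the surface. They found central charge $0$ in the dilute phase and $-2$ in the dense phase. In terms of Liouville quantum gravity (LQG), the dilute polymer should be SLE$_{8/3}$ on $\sqrt{8/3}$-LQG, and the dense polymer should be SLE$_8$ on $\sqrt2$-LQG. Gwynne and Miller \cite{GMsaw} proved the first prediction. Here we prove the second in the scaling window which joins the two phases.

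\subsubsection{Gluing together Brownian disks}\label{sec-model}

Fix an integer $l\ge1$ and $\theta\ge0$. Consider pairs consisting of a quadrangulation of the sphere and a rooted, oriented, self-avoiding cycle of length $2l$ on it. Sample a pair with probability proportional to
\[
\Big(\tfrac1{12}\,e^{-\theta^2/(9l^2)}\Big)^{\#\text{faces}}.
\]
Divide distances by $(2l)^{1/2}$, give each vertex mass $\deg/(18l^2)$, and traverse the cycle in unit time.

For $\theta=0$, the finite-volume version \cite{GMdisk} of \cite{GMsaw} says that as $l\to\infty$ this converges in law to the metric gluing of two independent Boltzmann Brownian disks of perimeter $1$. The topology is the Gromov--Hausdorff--Prokhorov-uniform (GHPU) topology. Taking $\theta>0$ reweights the law by the bounded continuous function $e^{-\theta^2\op{area}/2}$, so the convergence persists. We write
\[
(\mcl X^\theta,\Delta^\theta,\mu^\theta,\lambda^\theta)
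\]
for the limiting space, metric, area measure and curve.

By \cite{GMglue,AHS}, this is the $\sqrt{8/3}$-LQG sphere with an independent SLE$_{8/3}$ loop, conditioned so that the loop has quantum length $1$ and weighted by $e^{-\theta^2\op{area}/2}$. In particular $\mcl X^\theta$ is a Riemann sphere. For large $\theta$ its area is close to $2/\theta$. Thus length$/\sqrt{\op{area}}$ is of order $\sqrt\theta$, and $\theta\to\infty$ is the dense limit.

\subsubsection{Earlier work}

Each side of the walk is known to degenerate to a continuum random tree when the perimeter is large compared with the square root of the area \cite{Bet,BMR}. Two independent such trees mate to give SLE$_8$ on $\sqrt2$-LQG \cite{DMS,MSsphere}. These two facts identify the candidate limit. They do not control the conformal structure or the metric of the glued surface, both of which are carried by the microscopic material that disappears when the trees form.

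Conformal convergence to $\sqrt2$-LQG is known for mated-CRT maps \cite{GMStutte}. It was recently proved for spanning-tree-weighted maps by Holden \cite{Hol} and by Holden and Yu \cite{HY}. The preprints \cite{OAI} obtain conformal and metric limits of FK maps, and the metric limit of tree-weighted maps. All of these models sit at a single critical point. In our setting the small scales are $\sqrt{8/3}$-LQG and the large scales are $\sqrt2$-LQG, so the result is a crossover between two theories. Off-critical SLEs are discussed in \cite{MakS}. We do not use \cite{Hol,HY,OAI}.

\subsection{Main results}

Throughout, ``conformal'' means injective and either holomorphic or antiholomorphic. All the laws we consider are invariant under reflection.

\subsubsection{Spherical case}

Let $(\wh\C,h)$ be the unit-area $\sqrt2$-LQG sphere, with area measure $\mu_h$. Let $\eta:[0,1]\to\wh\C$ be an independent space-filling SLE$_8$ loop, parameterized by $\mu_h$.

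\begin{thm}\label{thm-sphere}
There is a coupling of the spaces $\mcl X^\theta$ with $(h,\eta)$, and there are conformal bijections $G_\theta:\mcl X^\theta\to\wh\C$, such that in probability as $\theta\to\infty$,
\[
G_\theta\circ\lambda^\theta\to\eta\quad\text{uniformly},\qquad \tfrac\theta2\,(G_\theta)_*\mu^\theta\to\mu_h\quad\text{weakly}.
\]
The same holds if $\mcl X^\theta$ is conditioned to have area exactly $2/\theta$.
\end{thm}

By scaling, the last statement concerns the unit-area Brownian sphere with an SLE$_{8/3}$ loop conditioned to have quantum length $\sqrt{\theta/2}\to\infty$.

Let $d$ be the Hausdorff dimension of the $\sqrt2$-LQG metric. It is known that $3.55<d<3.64$ \cite{GP}.

\begin{thm}\label{thm-dist}
There is a universal constant $A$ with the following property. In the setting of Theorem~\ref{thm-sphere}, let $B,B'\subset\wh\C$ be disjoint closed round disks. With probability tending to $1$,
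\[
(\log\theta)^{-A}\le \theta^{\frac12-\frac1d}\,\Delta^\theta\big(G_\theta^{-1}(B),G_\theta^{-1}(B')\big)\le(\log\theta)^{A}.
\]
\end{thm}

In discrete terms, a cycle of length $L\sqrt n$ in a quadrangulation with about $n$ faces multiplies macroscopic distances by $L^{2/d-1/2+o(1)}$, when $n\to\infty$ and then $L\to\infty$. The exponent is positive.

\subsubsection{Whole-plane case}

Let $(X^\theta,\Delta^\theta,\mu^\theta,\lambda^\theta)$ now be the gluing of two independent Brownian half-planes with skewness $\theta$ (Section~\ref{sec-bhp}) along their whole boundaries. For $\theta=0$ this is the limit in \cite[Theorem 1.2]{GMsaw}. Let $(\C,h,0,\infty)$ be the $\sqrt2$-quantum cone, and let $\eta:\R\to\C$ be an independent whole-plane space-filling SLE$_8$ parameterized by $\mu_h$.

\begin{thm}\label{thm-plane}
There is a coupling, and there are conformal maps $F_\theta:X^\theta\to\C$, such that in probability $F_\theta\circ\lambda^\theta\to\eta$ locally uniformly and $\frac\theta2(F_\theta)_*\mu^\theta\to\mu_h$ vaguely.
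\end{thm}

\begin{remark}[What is not proved]
These theorems concern the iterated limit $l\to\infty$, then $\theta\to\infty$. The conformal structure is the intrinsic one of the scaling limit. We do not treat a discrete walk of fixed positive density. We also do not prove GHPU convergence as $\theta\to\infty$; Theorem~\ref{thm-dist} stops short of this by polylogarithmic factors.
\end{remark}

\subsection{Outline}

The starting observation is that the area penalty does not change the law of the boundary labels in the Schaeffer-type encoding of a Brownian half-plane. The label processes on the two sides of the walk are independent Brownian motions indexed by walk length, for every $\theta$. They are therefore \emph{exactly} the contour functions of a $\sqrt2$-quantum cone with an SLE$_8$. The rest of $X^\theta$ is a Poisson cloud of small labeled trees, which we can scatter in the plane according to $\mu_h$.

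\medskip\noindent
\textbf{Section~\ref{sec-prelim}} lists the results we use. In \textbf{Section~\ref{sec-local}} we draw $X^\theta$ in the plane, and show that the part above a Euclidean annulus is a local function of the fields and the cloud.

\medskip\noindent
\textbf{Section~\ref{sec-multi}} contains the main estimate. The conformal modulus of this part is tight, uniformly in the number of trees above the annulus. We cover the annulus by smaller ones, stopping at a bounded microscopic level except on a set of small area. This gives an inequality of the form $q\le C+q/2$ for a quantile $q$. The same covering compares distances.

\medskip\noindent
In \textbf{Section~\ref{sec-proof}} we deduce that subsequential limits of the uniformizing maps are quasiconformal. Rotation invariance and near-independence across scales then force them to be conformal. Finally we pass to the sphere.

\medskip\noindent
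Several ideas are borrowed. Covering by good annuli comes from the theory of LQG metrics \cite{MQ,GMlocal}, and Ding and Gwynne \cite{DG} used it to compare an approximate metric with a known limit. The scheme of first proving rough quasiconformality and then using isotropy appears, in a stationary Euclidean setting, in work of Ivrii and Markovi\'c \cite{IM}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notational conventions}

We write $B(z,r)$ for the open Euclidean disk, and $h_r(z)$ for the average of $h$ over its boundary. $\op{Mod}$ is the conformal modulus of a path family, that is, the infimum of $\int\rho^2$ over metrics $\rho$ in which every path has length at least $1$. The constants $c,C>0$ are universal. A \emph{square} is a closed square of side $100^{-n}$, $n\in\mathbb Z$, from the standard nested grids. Its side is $r_S$ and its center is $z_S$. Squares with disjoint interiors are called disjoint.

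\subsection{Brownian half-planes with skewness}\label{sec-bhp}

Let $\N$ be the It\^o measure of the Brownian snake, normalized so that $\N(1-e^{-a\sigma})=\sqrt{2a}$. An atom of $\N$ is a continuum random tree of area $\sigma$, with Brownian labels which vanish at the root. Its \emph{depth} is minus its smallest label. Put $\N^\theta=e^{-\theta^2\sigma/2}\N$. Then
\begin{equation}\label{eq-snake}
\N^\theta(\sigma)=\theta^{-1},\qquad \N^\theta(\sigma^2)=\theta^{-3},\qquad \N^1(\op{depth}>y)=3/\sinh^2y .
\end{equation}
The last formula is from \cite{Del}.

Let $b$ be $\sqrt3$ times a two-sided Brownian motion, and let $\Pi$ be a Poisson process with intensity $dt\otimes\N^\theta$. Give $t\in\R$ the label $b(t)$. Graft each tree of $\Pi$ at its time $t$ and add $b(t)$ to its labels. Let $Z$ be the label process of the resulting forest in contour order, and set
\[
D^\circ(u,u')=Z(u)+Z(u')-2\min_{[u,u']}Z .
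\]
The \emph{Brownian half-plane with skewness $\theta$} \cite{BMR} is the quotient by the largest pseudometric which is at most $D^\circ$ and vanishes on pairs coding the same point of the forest. Its boundary path is the image of $\R$, and its area measure is the image of Lebesgue measure in contour time. Multiplying distances by $a$, boundary lengths by $a^2$ and areas by $a^4$ turns $\theta$ into $\theta/a^2$.

Now replace $\R$ by $\R/\mathbb Z$, $b$ by $\sqrt3$ times a Brownian bridge, and the minimum by the larger of the minima over the two arcs. This gives the pointed Boltzmann Brownian disk of perimeter $1$ \cite{BM}, weighted by $e^{-\theta^2\op{area}/2}$. The unpointed disk is obtained by a further weighting by $1/\op{area}$.

We use three facts.
\begin{itemize}
\item[(B1)] These spaces are homeomorphic to the closed half-plane and the closed disk. Two contour times give the same point if and only if they code the same point of the forest or $D^\circ$ vanishes on them \cite{Bet,BM,BMR}.
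\item[(B2)] The metric gluing $X^0$ has the quotient topology. It is a $\sqrt{8/3}$-quantum cone, and the interface is an SLE$_{8/3}$-type curve \cite{GMglue,GMsaw}. Such curves are conformally removable \cite{RS,JS}.
\item[(B3)] On the Brownian half-plane or disk, random walk on the Poisson--Voronoi tessellation converges to Brownian motion modulo parameterization as the intensity tends to infinity. The convergence is quenched, in probability, and locally uniform in the starting point \cite[Theorem 1.1]{GMSvor}.
\end{itemize}

On a bounded time interval, the law of $\Pi$ for $\theta>0$ is equivalent to its law for $\theta=0$. So by (B2), $X^\theta$ is locally a $\sqrt{8/3}$-LQG surface.

By (B3), an area-preserving homeomorphism between open subsets of two such surfaces, however they are coupled, maps Brownian motion to Brownian motion off the interfaces if it is a local isometry. It is therefore conformal off the interfaces, and hence everywhere by removability. Thus $X^\theta$ is a simply connected non-compact Riemann surface, and \emph{area-preserving local isometries are conformal}.

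\subsection{Mating of trees}

From now on $\gamma=\sqrt2$ and $Q=2/\gamma+\gamma/2$, so that $\gamma Q=3$. Let $(h,\eta)$ be as in Theorem~\ref{thm-plane}.
\begin{itemize}
\item[(M1)] With a suitable normalization of quantum length, the left and right boundary length processes $b_-,b_+$ of $\eta$ are independent, and each is $\sqrt3$ times a two-sided Brownian motion. They determine $(h,\eta)$ as a curve-decorated quantum surface, and their increments on an interval $I$ determine the surface $\eta(I)$. The curve $\eta$ is continuous and proper. Its identifications are generated by the pairs $s<t$ with $b_\pm(s)=b_\pm(t)=\min_{[s,t]}b_\pm$ for one of the signs \cite{DMS}. Two independent Brownian excursions encode the unit-area sphere in the same way \cite{MSsphere}.
\item[(M2)] For each sign, the curve $y\mapsto\eta(\inf\{s\ge t:b_\pm(s)=b_\pm(t)-y\})$ is the \emph{flow line} from $\eta(t)$, parameterized by quantum length. The curve $\eta$ and the flow lines are functions of a whole-plane GFF $\wh h$, defined modulo a fixed constant and independent of $h$ \cite{IG4}. If $U'\Subset U$, then the segments of $\eta$ in $U'$, the increments of $b_\pm$ on them, and the flow lines in $U'$ are determined by $(h,\wh h)|_U$ \cite{IG4,GMSharm}.
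\item[(M3)] Embed the cone by dilating its circle-average embedding by an independent log-normal factor. On each open $U\Subset\C\setminus\{0\}$, the law of $h$ is then equivalent to that of a whole-plane GFF plus an independent Gaussian constant. This follows from the definition of the cone \cite{DMS}, Williams' path decomposition and the Cameron--Martin theorem.
\item[(M4)] The $\sqrt2$-LQG metric $D_h$ is a length metric which is locally determined by $h$. It is covariant under LQG coordinate changes, and $D_{h+a}=e^{\gamma a/d}D_h$ for constants $a$ \cite{GMmetric}.
\item[(M5)] Under the embedding by $\eta$, random walk on the mated-CRT map converges to Brownian motion modulo parameterization. The convergence is quenched and locally uniform in the starting point \cite{GMStutte}. This map is the adjacency graph of the cells $\eta([k\ep,(k+1)\ep])$.
\end{itemize}

\section{Drawing the glued surface in the plane}\label{sec-local}

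In this section we couple $X^\theta$ with the cone. We then show that its geometry depends locally on the coupled objects.

\subsection{Values and shadows}

Build the two half-planes of $X^\theta$ from the processes $b_\pm$ of (M1) and from independent Poisson processes $\Pi_\pm$. We say that a tree grafted at time $t$ is \emph{rooted at} $\eta(t)$. Given the fields, the trees of each sign then form a Poisson process in $\C$ with intensity $\mu_h\otimes\N^\theta$.

A point $x\in X^\theta$ has the \emph{value} $\eta(t)$ if it equals $\lambda^\theta(t)$ or comes from a tree grafted at $t$. A point may have several values. We say that $x$ \emph{touches} $E\subset\C$ if one of its values is in $E$, and that $x$ \emph{lies over} $E$ if all of them are.

The \emph{shadow} of a tree is the initial segment of the flow line of the same sign from its root, with quantum length equal to the depth of the tree. Single points also count as shadows.

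\begin{lem}\label{lem-basic}
\begin{enumerate}
\item[(i)] The relation ``$x$ has value $w$'' is closed, and the points touching a compact set form a compact set.
\item[(ii)] Any two values of a point are joined by a chain of at most four shadows.
\item[(iii)] Let $O$ be a neighborhood of a planar path from a value of $x$ to a value of $x'$. Then $x$ and $x'$ are joined by a path in $X^\theta$, each point of which has a value on a shadow meeting $O$.
\item[(iv)] The trees whose shadows meet a given compact set are grafted in a bounded time interval which depends only on $(h,\eta)$. The largest diameter of these shadows tends to $0$ in probability as $\theta\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The grafting time is a continuous proper function of contour time, and the quotient map is continuous and proper. This gives (i).

For (ii), suppose that $D^\circ(u,u')=0$ for contour times on one side, with grafting times $t<t'$ and common label $y$. Then $y\le\min_{[t,t']}b_\pm$, and both trees reach the label $y$. So both shadows contain the point at level $y$ on the merged flow line. Now apply (B1) on each side of the walk.

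For (iii), let $s<t$ satisfy $b_\pm(s)=b_\pm(t)=\min_{[s,t]}b_\pm$. In the contour interval from $s$ to $t$, take the first and the last visit to each label $y\le b_\pm(s)$ that is attained. These points form a path from $\lambda^\theta(s)$ to $\lambda^\theta(t)$. Each of them has label at most $b_\pm(s)$, so it has a value on a shadow containing $\eta(s)$. Now cover the planar path by finitely many cells $\eta(I)\subset O$. Move along $\lambda^\theta$ within each cell, and use the paths just built to pass between cells which meet. Finally join $x$ and $x'$ to the walk along their trees.

For (iv), suppose that $\eta^{-1}(K)\subset[-T,T]$. A flow line from $\eta(t)$ can meet $K$ only if $t$ lies between the last time before $-T$ and the first time after $T$ at which $b_\pm=\min_{[-T,T]}b_\pm-1$. The largest depth in this interval tends to $0$ by \eqref{eq-snake} and scaling. By (M1) and compactness, flow-line segments of small quantum length starting there have uniformly small diameter.
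\end{proof}

\subsection{Rings and local variables}

By scaling, the pair $(h,\theta)$ gives the same surface as $(h+\gamma^{-1}\log\theta,1)$, except that distances are multiplied by $\theta^{-1/2}$. Until Section~\ref{sec-proof} we therefore set $\theta=1$ and write $X=X^1$. The \emph{level} of $(z,r)$ is
\[
\ell(z,r)=\gamma h_{20r}(z)+3\log r .
\]
Quantum areas at this location and scale are of order $e^{\ell}$, and quantum lengths are of order $e^{\ell/2}$. For a square we put $\ell(S)=\ell(z_S,r_S)$.

For the \emph{ring} $(z,r)$, write $A(a,a')=\{ar<|w-z|<a'r\}$ and
\[
U=A(1,10),\qquad U'=A(2,9),\qquad V=A(3,8),\qquad V'=A(4,7).
\]
The \emph{data} of the ring are the fields $(h,\wh h)|_U$ and the trees rooted in $U'$. The ring is
\begin{itemize}
\item \emph{clean} if every tree rooted in $U'$ has a shadow of diameter at most $r/100$;
\item \emph{sealed} if no tree rooted outside $U'$ has a shadow meeting $V$;
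\item \emph{accurate} if it is clean and sealed.
\end{itemize}
Cleanliness is determined by the data. Given the data, the ring is sealed with positive probability, since the offending trees have finite intensity by Lemma~\ref{lem-basic}(iv) and \eqref{eq-snake}. In an accurate ring, the set of values of a point touching $\ol{V'}$ has diameter at most $r/25$.

\begin{lem}\label{lem-local}
Consider two coupled cone configurations, each with a law absolutely continuous with respect to the one above. Suppose that each contains an accurate ring, and that the data of the two rings agree up to a similarity of the plane. Then the parts of the two surfaces lying over $V'$ are related by a bijection which preserves values and area and is a local isometry. In particular it is conformal.
\end{lem}

\begin{proof}
By (M2), the two configurations have the same segments of $\eta$ in $U'$, with the same increments of $b_\pm$ and the same trees. This matches the contour times with values in $V$.

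Let $u<u'$ be contour times on one side, with grafting times $t\le t'$ and with values in a compact subset of $V'$. We claim that if $D^\circ(u,u')<\ep$ in one configuration, with $\ep$ small, then $D^\circ(u,u')$ is the same in the other. This is clear if $t=t'$.

Otherwise let $y=\min_{[u,u']}Z$. Then $y\le\min_{[t,t']}b_\pm$, and $y$ is at most $\ep$ below the lowest label of each of the two trees. So the flow lines from $\eta(t)$ and $\eta(t')$ merge within quantum length $\ep$ of the two shadows. For small $\ep$ they stay in $V$ until they merge. The data therefore determine the order of $t$ and $t'$, and the heights of $b_\pm(t)$ and $b_\pm(t')$ above $\min_{[t,t']}b_\pm$.

A tree grafted strictly between $t$ and $t'$ affects $y$ only if it goes below this minimum. Its shadow then contains the merging point. In either configuration such a tree is rooted in $U'$, since the ring is sealed. Its position relative to $t$ and $t'$ is read from the way its shadow merges with the two flow lines. This proves the claim.

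Distances in $X$ are infima over chains of $D^\circ$-steps, tree identifications and crossings of the walk. The set of points over $V'$ is open, so a short chain which starts there stays there. The claim thus gives a local isometry. It preserves area because it preserves the trees.
\end{proof}

A \emph{local variable} is a quantity which takes a prescribed value on unclean rings, and which on accurate rings is a function of $h|_U$ and of the part of $X$ over $V'$. We require it to be covariant under translations and dilations. Apply Lemma~\ref{lem-local} to two conditionally independent sealed completions of the data. This shows that a local variable agrees on sealed rings with a function of the data, and we use this function as its definition on all rings.

A \emph{crossing} of an accurate ring is a path over $V'$, from a point touching $\ol{B(z,5r)}$ to a point touching $\C\setminus B(z,6r)$. Any path in $X$ between two such points contains a crossing. We will use three local variables:
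\begin{itemize}
\item $\ms C(z,r)$ is the modulus of the family of crossings;
\item $\ms L(z,r)$ is the infimum of the $\Delta$-lengths of crossings;
\item $\ms S(z,r)$ is the infimum of the one-dimensional Hausdorff measures of compact sets over $V'$ which meet every crossing.
\end{itemize}
On unclean rings set $\ms C=\ms S=\infty$ and $\ms L=0$.

On clean rings, $\ms C<\infty$ and $\ms L>0$, because crossings join two disjoint closed sets, one of which is compact. Also $\ms S<\infty$. Indeed, separate these two sets by finitely many smooth loops and replace each by a nearby piecewise geodesic loop. This does not change intersection numbers mod $2$ with crossings.

Let $\PP_j$ be the law under which $h$ is a whole-plane GFF normalized by $\ell(z,r)=j$, with $\wh h$ independent and with Poisson trees as above. By (M3), the law of the data of the ring $(z,r)$ under $\PP_j$ is equivalent to its law in a cone whose origin is away from the ring. So local variables are defined $\PP_j$-a.s., and their laws depend only on $j$. By the Cameron--Martin theorem, these laws are uniformly absolutely continuous with respect to one another for $j$ in a compact set.

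\section{Multi-scale estimates}\label{sec-multi}

The goal of this section is to bound $\ms C$, $\ms L$ and $\ms S$ at high levels. The only thing we use about their laws at a fixed level is that they are finite and non-zero on clean rings.

\subsection{Iterating across scales}

\begin{lem}\label{lem-iterate}
Let $r_i=100^{1-i}r_1$. Suppose that on $B(z,20r_1)$ the field $h$ is a whole-plane GFF with $h_{20r_1}(z)=0$, plus an independent constant. Let $E_i$ be an event determined by the data and the level of the ring $(z,r_i)$, whose conditional probability given that level is at most $p$. Then
\[
\PP[E_1\cap\dots\cap E_m]\le(C_0p)^{m/2}
\]
for a universal constant $C_0$.
\end{lem}

\begin{proof}
Split $h$ and $\wh h$ into their circle averages about $z$ and their lateral parts, which are independent of the averages. In the variable $\log|w-z|$, the Fourier modes of the lateral parts are independent stationary Ornstein--Uhlenbeck processes with rates $n\ge1$.

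Linear functionals of the lateral parts in the $i$th and $k$th rings therefore have correlation at most $10^{1-2|i-k|}$. The sum of these numbers over $k\ne i$ is less than $1$. So the joint covariance is at most twice its block-diagonal part. For Gaussian vectors with this property,
\[
\E\prod_i f_i\le\prod_i(\E f_i^2)^{1/2}
\]
whenever $f_i\ge0$ is a function of the $i$th block \cite[Theorem 1]{CDP}. This extends to our fields by martingale convergence.

Given the fields, the trees in different rings are independent. Writing $\mcl R$ for the circle average processes, we get
\[
\PP[E_1\cap\dots\cap E_m\mid\mcl R]\le\prod_i\PP[E_i\mid\mcl R]^{1/2}.
\]
The $i$th factor depends only on the averages at radii in $[r_i,20r_i]$. Condition on the averages at radii at least $r_{i-1}=100r_i$. The average of $\wh h$ at radius $20r_i$, which takes values in a circle, then has density at most $C_0$ with respect to its uniform stationary law. Circle averages have independent increments. So the conditional mean of $\PP[E_i\mid\mcl R]$ is at most $C_0p$. Integrate from the innermost ring outward, using Jensen's inequality at each step.
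\end{proof}

\subsection{Covering by good rings}

Fix $p\in(0,1)$ with $(C_0p)^{1/2}\le100^{-27}$. Let $\ms V$ be a non-negative local variable which is finite on clean rings. Step~2 below, which does not involve $\ms V$, provides $\ell_0$ such that a ring is clean with $\PP_j$-probability at least $1-p/2$ for all $j\ge\ell_0$. Put
\[
q_{\ms V}(K)=\inf\{M:\ \PP_j[\ms V>M]\le p\text{ for all }j\in[\ell_0,K]\}.
\]
This is non-decreasing in $K$. It is finite by uniform absolute continuity.

Let $r$ be a power of $100$, let $j=\ell(z,r)$, and let $m=\lfloor10^{-4}j\rfloor$. Call a square \emph{eligible} if it meets $B(z,10r)$ and its side lies in $[100^{-11m}r,100^{-10m}r]$. For a small constant $c_0>0$, let $\ms F(z,r)$ be the following event.
\begin{enumerate}
\item[(a)] Every tree rooted in $B(z,15r)$ has a shadow of diameter at most $100^{-11m-1}r$.
\item[(b)] Every eligible square has level in $[j/2,(1-c_0)j]$.
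\item[(c)] $B(z,10r)$ is covered by eligible squares $S$ which have a \emph{witness}. This is a center $w_S\in S$ of an eligible square of the smallest size, such that $\ms V(w_S,r_S)\le q_{\ms V}((1-c_0)j)$.
\end{enumerate}
This event depends only on the configuration in $B(z,20r)$ and on $j$. We write $\ms F(S)=\ms F(z_S,r_S)$. The maximal squares in (c) which are contained in $S$ are the \emph{children} of $S$. They tile $S$.

\begin{lem}\label{lem-cover}
If $c_0$ is a small enough universal constant, then $\PP_j[\ms F(z,r)^c]\le Ce^{-cj}$ for all large $j$.
\end{lem}

\begin{proof}
Take $(z,r)=(0,1)$. For $|w|\le16$, $i\ge1$ and $t=i\log100$, the variable $\ell(w,100^{-i})-j$ is Gaussian with mean $-3t$ and variance $2t$. It is independent of the field in $B(w,20\cdot100^{-i})$ modulo constants, so Lemma~\ref{lem-iterate} applies at $w$.

\step{Step 1: levels.} For $i\le13m$ we have $3t\le j/4$. So the probability that $\ell(w,100^{-i})<j/2$ is at most $e^{-j^2/(64t)}\le e^{-2j}$. We take a union bound over $i\le13m$ and over the $O(100^{26m})$ centers of squares of side at least $100^{-13m}$. The total is at most $Ce^{-j}$.

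For $10m\le i\le11m$,
\[
\PP_j\big[\ell(w,100^{-i})>j-t/50\big]\le e^{-(2.98)^2t/4}\le100^{-22.2m}.
\]
There are $O(100^{22m})$ centers of eligible squares. So outside an event of probability $Ce^{-cj}$, all of them have level at most $(1-c_0)j$ at all of these scales. This gives (b).

\step{Step 2: shadows.} In a ring, consider the shortest quantum length of a flow-line segment which crosses $A(5,6)$. It is determined by the fields on $U$. It is positive by (M1) and compactness, and it scales like $e^{\ell/2}$. Choose $\kappa>0$ so that it is less than $\kappa e^{\ell/2}$ with probability at most $p$.

Apply Lemma~\ref{lem-iterate} to the scales $12m<i\le13m$, at the centers of the squares of side $100^{-13m}$. By the choice of $p$, a union bound costs $O(100^{-m})$. Together with Step~1, this shows that each of these centers has a ring of radius $r'\le100^{-12m}$ whose flow-line crossings have quantum length at least $\kappa e^{j/4}$.

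We have $\E_j[\mu_h(B(0,15))]\le Ce^j$. So by \eqref{eq-snake}, the probability that a tree rooted in $B(0,15)$ has depth at least $\kappa e^{j/4}$ is at most $Ce^{-j}$. If there is no such tree, every shadow has diameter at most $12\cdot100^{-12m}$. This gives (a).

\step{Step 3: witnesses.} Apply Lemma~\ref{lem-iterate} at the centers of the smallest eligible squares, with $10m<i\le11m$ and
\[
E_i=\big\{\ell(w,100^{-i})\in[j/2,(1-c_0)j],\ \ms V(w,100^{-i})>q_{\ms V}((1-c_0)j)\big\}.
\]
For $j\ge2\ell_0$, each $E_i$ has conditional probability at most $p$. A union bound and Step~1 give (c).
\end{proof}

In a cone configuration, call a square $S$ \emph{safe} if every shadow meeting $B(z_S,12r_S)$ has diameter at most $r_S/100$. Then every ring $(w,r_S)$ with $w\in S$ is accurate. By (a),
\begin{equation}\label{eq-safe}
\text{if $S$ is safe and $\ms F(S)$ occurs, then the children of $S$ are safe.}
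\end{equation}

\subsection{A uniform bound for moduli}

We first bound a modulus in $X$ in terms of a covering.

\begin{lem}\label{lem-chain}
Let $u:\C\to[0,1]$ be smooth, and let $K$ be a compact neighborhood of the support of $\nabla u$. Let $\Gamma$ be a family of paths in $X$ from points touching $\{u=0\}$ to points touching $\{u=1\}$. Suppose that each point of these paths either touches $K$ or lies over a single component of $\C\setminus\op{supp}\nabla u$.

Let $K$ be covered by finitely many squares $S$, each with an accurate ring $(w_S,r_S)$, where $w_S\in S$. Let $o_S$ be the oscillation of $u$ on $B(w_S,7r_S)$. If all $o_S\le1/2$, then
\[
\op{Mod}(\Gamma)\le4\sum_So_S^2\,\ms C(w_S,r_S).
\]
\end{lem}

\begin{proof}
Let $\rho_S$ be admissible for the crossings of the ring $(w_S,r_S)$, and put $\rho=\max_So_S\rho_S$. Then $\int\rho^2\le\sum_So_S^2\int\rho_S^2$.

Follow a path of $\Gamma$ until it touches $K$, say in the square $S$. Continue until it touches $\C\setminus B(w_S,6r_S)$. Call this a step, and repeat. There are finitely many steps, and all but possibly the last are completed.

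A completed step contains a crossing, so its $\rho$-length is at least $o_S$. All values seen during a step lie in $B(w_S,7r_S)$, so $u$ changes by at most $o_S$ on them. Between steps, $u$ is constant on the values, by our hypothesis and Lemma~\ref{lem-basic}(i). Since $u$ changes by $1$ in total, the path has $\rho$-length at least $1/2$.
\end{proof}

\begin{prop}\label{prop-modulus}
We have $M:=\sup_Kq_{\ms C}(K)<\infty$.
\end{prop}

\begin{proof}
Write $q=q_{\ms C}$ and take $\ms V=\ms C$ in the definition of $\ms F$. Fix a large $J$ and let $K\ge J$. We work under $\PP_K$ with the ring $(0,1)$, on the event $\ms F(0,1)$. The ring is clean by (a).

Complete its data to a cone configuration in which the ring is sealed. This is allowed by Section~\ref{sec-local}, and it changes nothing in $U'$. Every shadow meeting $V$ now satisfies the bound in (a).

\step{Step 1: refining the covering.} Start with the maximal squares in (c) which meet $\ol{A(5.1,5.9)}$. They are safe. Whenever the current family contains a square $S$ with $\ell(S)\ge J/2$ for which $\ms F(S)$ occurs, replace $S$ by its children. By (b), levels decrease geometrically, so this procedure stops. We obtain a finite disjoint family $\mcl S$ which covers $\ol{A(5.1,5.9)}$. Its squares are safe by \eqref{eq-safe}. They are of two types.
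\begin{itemize}
\item If $\ell(S)<J/2$, then by (b) the parent of $S$ has level less than $J$. So $\ms C(w_S,r_S)\le q(J)$.
\item Otherwise $\ell(S)\ge J/2$ and $\ms F(S)$ fails. We still have $\ms C(w_S,r_S)\le q(K)$.
\end{itemize}

Apply Lemma~\ref{lem-chain} with a fixed radial $u$ which vanishes on $B(0,5.2)$ and equals $1$ off $B(0,5.8)$. This gives
\begin{equation}\label{eq-rec}
\ms C(0,1)\le C_1\big(q(J)+q(K)\,\mcl A\big).
\end{equation}
Here $\mcl A$ is the sum of $r_S^2$ over \emph{all} squares $S\subset B(0,7)$ with $r_S<1$ and $\ell(S)\ge J/2$ for which $\ms F(S)$ fails.

\step{Step 2: the area of the failing squares.} Given $\ell(S)$, the configuration in $B(z_S,20r_S)$ has the law that it has under $\PP_{\ell(S)}$. The squares of each size have bounded total area. So by Lemma~\ref{lem-cover},
\[
\E_K[\mcl A]\le C\sum_{n\ge1}\E\big[e^{-cW_n}\mathbf 1_{W_n\ge J/2}\big],
\]
where $W$ is a Gaussian random walk started at $K$, with steps of mean $-3\log100$ and variance $2\log100$. The expected number of visits of $W$ to any unit interval is bounded. Hence $\E_K[\mcl A]\le Ce^{-cJ/2}$, uniformly in $K$.

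\step{Step 3: conclusion.} Choose $J$ so large that for every $K\ge J$, the events $\ms F(0,1)^c$ and $\{C_1\mcl A>1/2\}$ each have $\PP_K$-probability at most $p/2$. We may assume $C_1\ge1$. Applying \eqref{eq-rec} at every level in $[J,K]$ gives
\[
q(K)\le C_1q(J)+q(K)/2 .
\]
Since $q(K)$ is finite, $q(K)\le2C_1q(J)$.
\end{proof}

\subsection{Comparison of distances}

For a ring, let $\ms d$ be the $D_h$-distance across $A(2,4)$. Let $\ms a$ be the infimum of the $D_h$-lengths of loops going around $A(7,8)$. By (M4),
\[
\ms R=\max\{\ms S/\ms d,\ \ms a/\ms L\}
\]
is a local variable.

\begin{prop}\label{prop-metric}
There is a universal constant $A'$ such that $\PP_j[\ms R\le j^{A'}]\to1$ as $j\to\infty$.
\end{prop}

\begin{proof}
Take $\ms V=\ms R$ and put $q=q_{\ms R}((1-c_0)j)$. Work on $\ms F(0,1)$, with a sealed completion as before. Every point of $A(4.5,6.5)$ is within distance $2r'$ of the center of an accurate ring $(w,r')$ with $\ms R(w,r')\le q$. Call these rings good.

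\step{Step 1: separating sets.} Let $P$ be a loop around $A(5.4,5.6)$ of nearly minimal $D_h$-length. Take a good ring $(w,r')$ for the current point of $P$, follow $P$ until it leaves $B(w,4r')$, and repeat until $P$ has been traversed once. Each step has $D_h$-length at least $\ms d(w,r')$. Together the steps traverse $P$ at most twice.

A crossing of the ring $(0,1)$ has a point with values on both sides of $P$, or with a value on $P$. This point touches $B(w,5r')$ for one of the chosen rings, so the path crosses that ring. The union of separating sets for the chosen rings is therefore a separating set for $(0,1)$. Hence
\[
\ms S(0,1)\le2q\op{len}(P;D_h).
\]

\step{Step 2: crossings.} Take a crossing of $(0,1)$. Choose a good ring $(w,r')$ for a value of its current point, follow it until it touches $\C\setminus B(w,6r')$, and repeat. Stop when it touches $\C\setminus B(0,5.9)$. Each step has length at least $\ms L(w,r')\ge\ms a(w,r')/q$.

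For each step, choose a nearly minimal Jordan loop around the annulus $A(7,8)$ of its ring. The interior of this loop contains all values seen during the step, so consecutive interiors intersect. Discard the loops whose interiors are contained in other ones. The remaining loops have a connected union, which crosses $A(5.3,5.7)$. Hence the $D_h$-distance across $A(5.3,5.7)$ is at most $q\,\ms L(0,1)$.

\step{Step 3: iteration.} Steps 1 and 2 show that on $\ms F(0,1)$,
\begin{equation}\label{eq-Y}
\ms R(0,1)\le Y\,q_{\ms R}((1-c_0)j).
\end{equation}
Here $Y$ is a maximum of ratios of $D_h$-lengths, so its law does not depend on $j$. By Lemma~\ref{lem-cover}, $q_{\ms R}(K)\le Cq_{\ms R}((1-c_0)K)$ for large $K$. Thus $q_{\ms R}$ grows at most polynomially. Applying \eqref{eq-Y} once more proves the proposition.
\end{proof}

\section{Proof of main theorems}\label{sec-proof}

We now return to the cone, with the parameter $\theta\to\infty$. The results of Section~\ref{sec-multi} apply to the field $h+\gamma^{-1}\log\theta$, so each fixed ring has level $\log\theta+O(1)$. Away from the origin they transfer to the cone by (M3), with a density which does not depend on $\theta$.

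Since $X^\theta$ is simply connected and non-compact, there is a conformal map $F_\theta:X^\theta\to\C$. Normalize it by $F_\theta(\lambda^\theta(0))=0$ and $F_\theta(\lambda^\theta(1))=\eta(1)$. We will prove the following statement.

\begin{prop}\label{prop-main}
After composing $F_\theta$ with a reflection if necessary, the following holds in probability for each compact $K\subset\C$. We have $F_\theta(x)-w\to0$, uniformly over the points $x$ with a value $w\in K$. Moreover $K\subset F_\theta(X^\theta)$ with probability tending to $1$, and the values of $F_\theta^{-1}(w)$ tend to $w$ uniformly on $K$.
\end{prop}

\subsection{Subsequential limits are quasiconformal}

Consider the closed set of pairs $(w,F_\theta(x))$, where $w$ is a value of $x$. Closed subsets of $\C\times\wh\C$ form a compact space. So from any sequence $\theta\to\infty$ we can extract one along which these sets converge in law, jointly with $(h,\eta)$. By the Skorokhod representation, we may assume that they converge a.s., with $(h,\eta)$ fixed.

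Cover a compact set $K\subset\C\setminus\{0\}$ by finitely many fixed small squares. With probability tending to $1$, they are all safe (Lemma~\ref{lem-basic}(iv)) and all satisfy $\ms F$ (Lemma~\ref{lem-cover}). Their children are disjoint safe squares, with sides tending to $0$. Their witnesses satisfy $\ms C\le M$ by Proposition~\ref{prop-modulus}. Passing to a further subsequence, we may assume that a.s., for every compact set, this holds eventually and the convergence in Lemma~\ref{lem-basic}(iv) takes place.

\begin{lem}\label{lem-qc}
Almost surely, the limiting set is the graph of a quasiconformal map $f$, possibly orientation-reversing. We have $F_\theta(x)-f(w)\to0$, uniformly over the points $x$ with a value $w$ in a compact set. Each compact subset of $f(\C)$ is eventually contained in $F_\theta(X^\theta)$, and on it the values of $F_\theta^{-1}$ converge uniformly to $f^{-1}$.
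\end{lem}

\begin{proof}
\step{Step 1: a modulus inequality.} Let $u:\C\to[0,1]$ be smooth, with compactly supported gradient. Let $\Gamma_\theta(u)$ be the family of paths from points touching $\{u=0\}$ to points touching $\{u=1\}$. Suppose first that $u$ is constant near $0$. The squares above are disjoint, so the sum in Lemma~\ref{lem-chain} is bounded by a Riemann sum. This gives
\begin{equation}\label{eq-mod}
\limsup_{\theta\to\infty}\op{Mod}(\Gamma_\theta(u))\le CM\int|\nabla u|^2 .
\end{equation}
Making $u$ constant near $0$ costs arbitrarily little energy. So \eqref{eq-mod} holds for every $u$.

\step{Step 2: compactness.} Let $0<r<R$. By Lemma~\ref{lem-basic}(iii) and (iv), the points touching $\ol{B(z,r)}$ are contained in a continuum which lies over $B(z,r+o(1))$. Similarly, a point with a value outside $B(z,R)$ is joined to infinity by a path which does not touch $B(z,R-o(1))$. To see this, follow a planar path to a late point of $\eta$ and then follow $\lambda^\theta$.

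The complement of $F_\theta(X^\theta)$ in $\wh\C$ is connected. So Teichm\"uller's estimate for ring domains \cite{LV} and \eqref{eq-mod} give, for large $\theta$,
\begin{equation}\label{eq-qs}
\op{diam}F_\theta\big(\text{points touching }\ol{B(z,r)}\big)\le\omega(R/r)\,|F_\theta(x)-F_\theta(x')|
\end{equation}
whenever $x$ touches $\ol{B(z,r)}$ and $x'$ touches $\C\setminus B(z,R)$. Here $\omega$ is a deterministic finite function on $(1,\infty)$ which tends to $0$ at infinity.

Take $x'$ to be whichever of $\lambda^\theta(0),\lambda^\theta(1)$ has the farther value, and apply \eqref{eq-qs} along a chain of disks starting at $0$. This shows that $F_\theta$ is bounded on the points touching any compact set. Letting $R/r\to\infty$ in \eqref{eq-qs} gives asymptotic equicontinuity. Hence the limit is the graph of a continuous function $f$, and the convergence is locally uniform.

If $f(z)=f(z')$ with $z\ne z'$, then \eqref{eq-qs} shows that $f$ is constant near $z$. A level set of $f$ containing two points would thus be both open and closed. This is impossible, since $f(0)\ne f(\eta(1))$. So $f$ is a homeomorphism onto its image.

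\step{Step 3: the inverse.} Apply Lemma~\ref{lem-basic}(iii) to short arcs of $\partial B(0,R)$. This gives a loop in $X^\theta$ whose image under $F_\theta$ follows $f(\partial B(0,R))$ up to an error $o(1)$. The image therefore winds around each point of $f(B(0,R-1))$. As $F_\theta(X^\theta)$ is simply connected, it contains these points.

Their preimages are separated from infinity by the loop. By Step~2, they lie over $B(0,R+1)$. The convergence of the values of $F_\theta^{-1}$ now follows from that of $F_\theta$.

\step{Step 4: quasiconformality.} Let $\mcl R\Subset\C$ be a ring domain. Let $u$ equal $0$ near one of its complementary components and $1$ near the other. By Step~3, for large $\theta$ every path crossing $f(\mcl R)$ is mapped by $F_\theta^{-1}$ into $\Gamma_\theta(u)$. So \eqref{eq-mod} gives $\op{cap}f(\mcl R)\le CM\op{cap}\mcl R$. This inequality for all ring domains characterizes quasiconformal maps \cite{LV}.
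\end{proof}

\subsection{Proof of Theorem~\ref{thm-plane}}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
Reflecting $F_\theta$ if necessary, assume that $f$ preserves orientation. We must show that its Beltrami coefficient vanishes.

\step{Step 1: a local test for anisotropy.} For $|\nu|<1$, put $A_\nu(w)=w+\nu\bar w$. Use coordinates in which the ring under consideration is $(0,1)$. For $\delta>0$, let $\ms G_\nu$ be the event that the ring is clean and that there exist two maps, each holomorphic or antiholomorphic on every component of its domain:
\begin{itemize}
\item a function $F$ on the part of $X^\theta$ over $V'$, with $|F(x)-A_\nu(w)|\le\delta$ for each value $w$ of $x$;
\item a map $\Phi$ from $A_\nu(A(5,6))$ into this part, such that the values of $\Phi(y)$ are within $\delta$ of $A_\nu^{-1}(y)$.
\end{itemize}
The indicator of $\ms G_\nu$ is a local variable. Rotating the ring turns $\ms G_\nu$ into $\ms G_{\nu'}$ with $|\nu'|=|\nu|$, and all arguments of $\nu'$ arise in this way. The law $\PP_j$ is rotation invariant, so $\PP_j[\ms G_\nu]$ depends only on $|\nu|$, $\delta$ and $j$.

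Suppose that $\ms G_\nu$ and $\ms G_{\nu'}$ both occur, with maps $(F,\Phi)$ and $(F',\Phi')$. Then $F'\circ\Phi$ is holomorphic or antiholomorphic, and it is within $3\delta$ of $A_{\nu'}\circ A_\nu^{-1}$. If $\nu\ne\nu'$, this linear map is neither holomorphic nor antiholomorphic. So the two events are disjoint when $\delta$ is small.

Fix an integer $N\ge2C_0$. Considering $N$ equally spaced arguments, we see that for each $\nu\ne0$ there is $\delta>0$ such that $\PP_j[\ms G_\nu]\le1/N$ for all $j$. By Lemma~\ref{lem-iterate} and (M3), for fixed $z\ne0$ and small fixed $r$,
\begin{equation}\label{eq-iso}
\lim_{m\to\infty}\ \sup_\theta\ \PP\big[\ms G_\nu\text{ occurs for the ring }(z,100^{-i}r),\ 1\le i\le m\big]=0 .
\end{equation}

\step{Step 2: the limit is conformal.} A quasiconformal map is differentiable, with non-zero Jacobian, almost everywhere. Suppose that $f$ is not a.s.\ conformal. By Fubini's theorem there is a fixed $z\ne0$ at which, with positive probability, $f$ is differentiable with non-zero Jacobian and non-zero Beltrami coefficient. Let $\nu\ne0$, $|\nu|<1$, be in the support of the law of this coefficient, and let $\delta$ be as in Step~1.

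There are then $r>0$ and an event of positive probability on which, for all $r'\le r$, the map
\[
w\mapsto\frac{f(z+r'w)-f(z)}{r'\,\partial f(z)}
\]
is within $(1-|\nu|)\delta/10$ of $A_\nu$ on $B(0,8)$. On this event, Lemma~\ref{lem-qc} shows that each ring $(z,100^{-i}r)$ satisfies $\ms G_\nu$ for all large $\theta$. Indeed, we may take $F$ to be $(F_\theta-f(z))/(r'\partial f(z))$ and $\Phi$ to be its inverse. By Fatou's lemma this contradicts \eqref{eq-iso}.

So $f$ is an injective entire function which fixes $0$ and $\eta(1)$, and hence is the identity. The limit does not depend on the subsequence, so the convergence holds in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-plane}]
The point $\lambda^\theta(t)$ has the value $\eta(t)$, so Proposition~\ref{prop-main} gives the convergence of the curve. By \eqref{eq-snake}, the total area of the trees grafted in a bounded interval $I$ has mean $2|I|/\theta$ and variance $2|I|/\theta^3$. Since $\mu_h$ is the image of Lebesgue measure under $\eta$, Proposition~\ref{prop-main} also gives the convergence of the measure.
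\end{proof}

\subsection{Proof of Theorems~\ref{thm-sphere} and~\ref{thm-dist}}

\begin{proof}[Proof of Theorem~\ref{thm-sphere}]
\step{Step 1: the coupling.} The area of a pointed disk with parameter $\theta$ has the inverse Gaussian density, proportional to $a^{-3/2}e^{-1/(2a)-\theta^2a/2}$. From this formula, weighting by the inverse areas of the two disks changes their law by $o(1)$ in total variation. The same is true given that the areas sum to $2/\theta$. We may therefore use pointed disks, built from independent bridges $b_\pm$ on $\R/\mathbb Z$ which do not depend on $\theta$.

Each bridge codes a continuum random tree, rooted at the time of its minimum. Re-root both trees at time $0$. By Vervaat's transformation and re-rooting invariance \cite{Ald}, the new contour functions $e_\pm$ are independent Brownian excursions, multiplied by $\sqrt3$. Let $(\wh\C,h,\eta)$ be the sphere which they encode. The functions $e_\pm$ and $b_\pm$ induce the same identifications of times. Define the values of points of $\mcl X^\theta$ as before. Call the images under $\eta$ of the times at which $b_-$ and $b_+$ are minimal the two \emph{poles}.

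Let $I\subset\R/\mathbb Z$ be a proper closed arc with rational endpoints. Extend the increments of $b_\pm$ on $I$, and the trees grafted in $I$, to a cone configuration by sampling the rest independently. We let $I$ start at time $0$ of the cone. The law of this configuration has a density with respect to the standard one which does not depend on $\theta$.

Conditioning on the total area multiplies this density by at most a constant $C(I)$. Indeed, the area outside $I$ has density at most $C(I)\theta^{3/2}$, while the total area has density at least $c\theta^{3/2}$ at its mean $2/\theta$. So in both cases Proposition~\ref{prop-main} holds for this cone. Covering the circle by two arcs, we also see that the largest depth tends to $0$ and that the law of large numbers for areas holds on every arc.

\step{Step 2: charts.} Call $t\in I$ \emph{inner} if each of $b_\pm$ goes below its value at $t$ both before and after $t$ within $I$. Let $O_I\subset\wh\C$ be the open set of points all of whose preimages under $\eta$ are inner. Inner times have the same identifications in the sphere and in the cone. This gives a homeomorphism $\varphi_I$ from $O_I$ onto an open subset of $\C\setminus\{0\}$.

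The map $\varphi_I$ is conformal. To see this, note that the mated-CRT maps of the sphere and of the cone agree on compact subsets of $O_I$ once the cells are small. Statement (M5) holds on the sphere away from $\eta(0)$, since the increments of $e_\pm$ on compact subintervals of $(0,1)$ are absolutely continuous with respect to Brownian increments. So $\varphi_I$ maps Brownian motion to Brownian motion away from at most one point, and that point is removable.

The sets $O_I$ cover the complement of the poles. Indeed, a.s.\ no time is a one-sided local minimum of both $b_-$ and $b_+$. By L\'evy's theorem and time reversal, this reduces to the fact that two independent Brownian motions have no common zero at a positive time. So the preimages of a point are identified through at most one of the two bridges. Unless the point is a pole, they lie in a proper arc on which that bridge stays at or above their common height, and beyond whose ends it goes lower. The other bridge goes lower immediately on both sides of each preimage. A slightly larger arc $I$ makes them all inner.

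Over a compact subset of $O_I$, the surface $\mcl X^\theta$ and the glued surface of the cone are locally isometric for large $\theta$. This is because depths tend to $0$, while a contour interval which leaves $I$ passes a label lower by a fixed amount, so that it cannot give a short $D^\circ$-step.

Proposition~\ref{prop-main} now provides, for each small disk $O\Subset O_I$, conformal maps $\Phi_\theta:O\to\mcl X^\theta$ with two properties. The values of $\Phi_\theta(w)$ tend to $w$ uniformly. For each compact $K\subset O$, the image of $\Phi_\theta$ eventually contains all points touching $K$. We pass to a subsequence along which this holds a.s.\ for countably many disks covering the complement of the poles.

\step{Step 3: patching.} Fix three times $t_1,t_2,t_3$, and let $G_\theta$ be a conformal bijection with $G_\theta(\lambda^\theta(t_k))=\eta(t_k)$. The transition maps between the charts $\Phi_\theta$ tend to the identity. So we can choose the orientation of $G_\theta$ so that all the maps $G_\theta\circ\Phi_\theta$ are eventually holomorphic.

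For small $O$, the maps $G_\theta\circ\Phi_\theta$ are injective and omit two of the points $\eta(t_k)$. They therefore form a normal family. Subsequential limits agree on overlaps, and define a meromorphic function on the complement of the poles which fixes three points. It is injective by Hurwitz's theorem. Hence it is the identity.

Thus $G_\theta(x)$ is uniformly close to the values of $x$, away from the poles. Finally, take a small circle around a pole. As in Step~3 of Lemma~\ref{lem-qc}, there is a loop in $\mcl X^\theta$ whose image under $G_\theta$ follows this circle. The points with values well inside the circle are joined to one another off this loop. They are also joined off the loop to points whose images lie inside the circle. So their images lie inside as well. The convergence is therefore uniform on all of $\mcl X^\theta$. The statements about the curve and the measure follow as in the proof of Theorem~\ref{thm-plane}.
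\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-dist}]
Adding $\gamma^{-1}\log\theta$ to $h$ multiplies $D_h$ by $\theta^{1/d}$. Returning from skewness $1$ to skewness $\theta$ multiplies distances in the glued surface by $\theta^{-1/2}$. So Proposition~\ref{prop-metric} and (M3) give the following for any fixed ring in the cone which is far from the origin compared with its radius. With probability tending to $1$, the ring is accurate and
\begin{equation}\label{eq-ring}
\ms L\ge\theta^{\frac1d-\frac12}(\log\theta)^{-A'-1},\qquad \ms S\le\theta^{\frac1d-\frac12}(\log\theta)^{A'+1},
\end{equation}
where lengths are now measured with $\Delta^\theta$. Through the charts $\varphi_I$, the same holds for small rings in $\mcl X^\theta$. By the previous proof, $G_\theta(x)$ is uniformly close to the values of $x$.

For the lower bound, take a circle which separates $B$ from $B'$ and avoids the poles. Cover it by the inner disks of finitely many small rings whose outer disks avoid $B'$. A path from $G_\theta^{-1}(B)$ to $G_\theta^{-1}(B')$ crosses one of these rings. Now apply \eqref{eq-ring}.

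For the upper bound, take a circle through the interiors of $B$ and $B'$ which avoids the poles. Cover it by the inner disks of finitely many very small rings, and let $\Sigma$ be the union of nearly optimal separating sets for these rings. Fix a point on each side of the circle. As in Step~1 of Proposition~\ref{prop-metric}, $\Sigma$ separates the preimages of these two points in $\mcl X^\theta$. Since $\mcl X^\theta$ is a sphere, some connected component $\Sigma_0$ of $\Sigma$ also separates them.

Join the two points by a path which comes near the circle only in the interior of $B$. Its preimage under $G_\theta$ must meet $\Sigma_0$, so $\Sigma_0$ meets $G_\theta^{-1}(B)$. In the same way it meets $G_\theta^{-1}(B')$. The diameter of a continuum is at most its one-dimensional Hausdorff measure. So \eqref{eq-ring} gives the upper bound, with $A=A'+2$.
\end{proof}

\end{document}
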